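\documentclass[11pt,reqno,a4paper]{article}
\usepackage[english]{babel}
\usepackage{times}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsa}{\lessapprox}
\newcommand{\step}[1]{\par\smallskip\textbf{#1}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

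\title{The planar stochastic Landau-Lifshitz-Gilbert equation with space-time white noise:\\ a sharp transition, with application to spin relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{\textit{Mathematics Subject Classification (2020):} 60H15, 60H17, 60K35, 82C20, 82D40.}
\footnotetext{\textit{Keywords and phrases:} critical stochastic PDEs, Landau-Lifshitz-Gilbert equation, weak coupling, reflection positivity.}}

\begin{abstract}
We study the Landau-Lifshitz-Gilbert equation in the plane driven by space-time white noise, which is a scaling critical problem. The equation is discretized with mesh $1/L$ and started from equilibrium at inverse temperature $\beta$. We determine its limit as $L,\beta\to\infty$ in terms of $\theta=\lim\log L/(2\pi\beta)$. For $\theta\ge1$ the solution tends to zero. For $0<\theta<1$ it tends to a vector of length $1-\theta$, and its fluctuations solve the linearized equation, with unchanged damping and gyromagnetic constants and with the variance of the noise multiplied by $1-\theta$. The stochastic harmonic map flow into the sphere is a particular case. We deduce the correlation of two spins uniformly in space and time, and find that a spin forgets its initial direction at time $e^{(4\pi+o(1))\beta}$. The proof combines a monotonicity in the scale, which comes from reflection positivity, with correctors built from Ward identities.
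\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

The state of a thin ferromagnetic film is described by a map $u$ from the plane to the unit sphere $\Sp\subset\R^3$. It precesses around the exchange field $\Delta u$ and is damped towards it. Since the work of Brown \cite{Brown}, temperature is modelled by a white noise acting as an additional field. With damping $\lambda>0$, gyromagnetic constant $\mu\in\R$ and inverse temperature $\beta$, this gives
\begin{equation}\label{LLG}\tag{LLG}
\partial_tu=\mu\,u\times\Delta u-\lambda\,u\times(u\times\Delta u)+\sqrt{2\lambda/\beta}\;u\times\xi ,
\end{equation}
where $\xi$ is an $\R^3$-valued space-time white noise. For $\mu=0$ one obtains the stochastic harmonic map flow, that is, the Langevin dynamics of the $O(3)$ sigma model.

Most of the mathematical literature replaces $\xi$ by a noise which is regular in space. Weak solutions were then constructed in \cite{BGJ}, and Gussetti and Hocquet \cite{GH} developed a pathwise theory in dimension one. In the introduction of \cite{GH} they note that white noise is the physical choice, and that in dimensions $d\ge2$ it is expected to make the equation ill-posed, as happens for the Allen-Cahn equation \cite{HRW}. They leave open whether a renormalization can give the evolution a meaning. In dimension one the equation is subcritical, and the case $\mu=0$ is covered by \cite{BGHZ}. In dimension two it is invariant under parabolic scaling, so regularity structures do not apply. In simulations the difficulty appears as a dependence of the results on the mesh size \cite{GK}.

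For several critical equations, a meaningful limit is obtained by letting the coupling vanish logarithmically with the cut-off. This \emph{weak coupling} regime is understood for multiplicative heat equations \cite{CSZ,DG}, for the anisotropic KPZ equation \cite{CET} and for the stochastic Burgers equation \cite{CGT}. These works use a linear drift or a Gaussian invariant measure, and \eqref{LLG} has neither.

The invariant measure of the discretized equation is the classical Heisenberg model. Polyakov \cite{Pol} and Br\'ezin and Zinn-Justin \cite{BZ} predicted that it is ordered up to distances of about $e^{2\pi\beta}$ and disordered beyond. Its Gaussian behaviour at bounded distances was proved in \cite{AGS}. Very recently, exponential decay of correlations was established in \cite{OA1,DHY}, and the continuum limit of the measure was constructed in \cite{OA2} by a renormalization group analysis along $\beta\sim(2\pi)^{-1}\log L$. The position of the equilibrium threshold is therefore known. We expect that the equal-time case of our theorems can also be extracted from \cite{OA2}, and we claim no novelty for it, although our proof is independent. These results do not concern the evolution, for which we only know of formal perturbative computations such as \cite{BJY}.

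Our aim is to determine the evolution in the whole weak coupling regime. Let $1/L$ be the mesh and let $\theta=\lim\log L/(2\pi\beta)$. We show in Theorem \ref{thm:main} that the solution is trivial in the limit exactly when $\theta\ge1$, and we identify its space-time fluctuations for every $\theta\in(0,1)$. The magnetization, the exchange stiffness and the friction all turn out to be multiplied by the same factor $1-\theta$. As a result $\lambda$ and $\mu$ need no renormalization, and only the strength of the noise changes. This is not a linearization around a constant map, since the mean square distance between a spin and the macroscopic direction tends to $2\theta$. As an application, Theorem \ref{thm:corr} gives the full space-time correlation of the spins, and with it their relaxation time.

The proof regards the average $m_\sigma$ of the spins at scale $e^{2\pi\beta\sigma}$ as a reverse martingale in $\sigma$. It has three parts.
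\begin{itemize}
\item An upper bound on the bracket of $m_\sigma$ comes from a sharp and conditional form of the sliding-scale infrared bound of Aizenman and Duminil-Copin \cite{ADC}. Like them, and like the recent work \cite{Qiu} on rotation invariance, we use axis and diagonal reflections together.
\item The matching lower bound comes from Ward identities, in the tradition of \cite{Mermin,AS}, applied to rotations which are corrected scale after scale. Ward identities are also used to lower a stiffness in \cite[Section 2]{OA2}, with a non-sharp constant. The iteration of correctors is inspired by \cite{CMOW,ABK}.
\item For the dynamics we show that rotating the spins about their local average is, up to a small error, a measure preserving motion. This identifies the transport coefficients, in the spirit of Varadhan's non-gradient method \cite{KL}. The vector field that remains is a damped parallel transport along $\sigma\mapsto m_\sigma$, as in the filtering of redundant noise in \cite{ELL}.
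\end{itemize}

\paragraph{Organization of the paper}
Section \ref{sec:main} describes the model and states the results. Section \ref{sec:apriori} collects the consequences of reflection positivity. Section \ref{sec:ren} constructs the correctors and computes the bracket of $m_\sigma$. Theorem \ref{thm:main} is proved in Section \ref{sec:dyn} and Theorem \ref{thm:corr} in Section \ref{sec:relax}. Appendix \ref{app} constructs the Gibbs measure.

\subsection{Frequently used notations}

We write $e_1,e_2,e_3$ for the canonical basis of $\R^3$ and $P(v)$ for the orthogonal projection onto $v^\perp$. Symmetric matrices are ordered as quadratic forms, and a scalar stands for a multiple of the identity. The relation $a\lesssim b$ means $a\le Cb$, and $a\lsa b$ means $a\le C\beta^Cb$, with $C$ independent of $\beta$. A quantity is \emph{negligible} if it is $O(\beta^{-N})$ for every $N$.

\paragraph{Lattice calculus}
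Let $\hat1,\hat2$ be the unit vectors of $\Z^2$. We set $\nabla_if(x)=f(x+\hat\imath)-f(x)$ and $\bar f_i(x)=\frac12(f(x+\hat\imath)+f(x))$, and on $\Z^2$ the symbol $\Delta$ is the lattice Laplacian. A \emph{form} is a pair $B=(B_1,B_2)$ of maps $\Z^2\to\R^3$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $\ell^2$, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. The Fourier multiplier with symbol $\chi$ is $\chi(D)$. We fix a smooth radial $\varrho\ge0$, supported in the open unit disc with $\varrho(0)>0$, and denote by $A_r$ the convolution with the probability kernel proportional to $\varrho(x/r)$. A function $f$ of the spins is identified with the stationary field $f(x)$ of its translates. In particular, $u$ also denotes the spin at the origin.

\paragraph{Test functions}
The space $\mathcal S_0$ consists of the real Schwartz functions on $\R^2$ whose Fourier transform has compact support in $\R^2\setminus\{0\}$. We set $\|\varphi\|_{\dot H^{-1}}^2=(2\pi)^{-2}\int|\hat\varphi(p)|^2|p|^{-2}dp$.

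\section{Settings and main results}\label{sec:main}

\subsection{Rotation fields and the Gibbs measure}

Let $X^a_x$ be the derivative along the rotation of $u(x)$ about $e_a$, and let $X_x=(X_x^a)_{a=1}^3$. A continuous function $F$ of $u\in(\Sp)^{\Z^2}$ is \emph{smooth} if for every $n$
\[
[F]_n:=\sum_{k\le n}\sum_{y_1,\dots,y_k}\|X_{y_1}\cdots X_{y_k}F\|_\infty<\infty .
\]
A \emph{rotation field} is a family of $\R^3$-valued smooth functions $g(x)$ with $\sum_x[g(x)]_n<\infty$ for every $n$. It acts through $X_g=\sum_xg(x)\cdot X_x$, so that $X_gu(x)=g(x)\times u(x)$. One has
\begin{equation}\label{bracket}
[X_g,X_h]=X_{[g,h]},\qquad [g,h]:=X_gh-X_hg-g\times h .
\end{equation}
With $u'=u(\hat\imath)$, let $J_i=u\times u'$ be the spin current and let $K_i=u\cdot u'-\frac12(u\otimes u'+u'\otimes u)$. Differentiation gives
\begin{equation}\label{XJ}
X_gJ_i=\bar g_i\times J_i+K_i\nabla_ig .
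\end{equation}
The \emph{divergence} of a rotation field is
\[
\D g:=\beta\langle\nabla g,J\rangle-\sum_xX_x\cdot g(x).
\]

\begin{proposition}\label{pro:gibbs}
For every $\beta>0$ there is a Gibbs measure $\nu_\beta$ for the weight $\exp(\beta\sum_{x,i}u(x)\cdot u(x+\hat\imath))$ with the following properties.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item It is invariant under $O(3)$ and under the symmetries of $\Z^2$.
\item\label{RP} If $\vartheta$ is the reflection in an axis or a diagonal of $\Z^2$, and $F$ is a real function of the spins in one of the two closed half-planes, then $\E[F\,\vartheta F]\ge0$.
\item\label{GD} For every deterministic summable form $B$, both $\E e^{\beta\langle B,\nabla u\rangle}$ and $\E e^{\beta\langle B,J\rangle}$ are at most $e^{\beta\|B\|^2/2}$.
\end{enumerate}
\end{proposition}

The proof is classical and is given in Appendix \ref{app}. We fix any such measure. The Gibbs property yields the Ward identity
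\begin{equation}\label{ward}
\E[X_gF]=\E[F\,\D g].
\end{equation}
Applying it twice, together with \eqref{bracket} and \eqref{XJ}, we obtain
\begin{equation}\label{isometry}
\E(\D g)^2=\beta\,\E\langle\nabla g,K\nabla g+\bar g\times J\rangle+\E\sum_{x,y,a,b}X^a_yg^b(x)\,X_x^bg^a(y)+O\Big(\E\sum_x|g(x)||X_xg(x)|\Big).
\end{equation}

\subsection{Notion of solution and main results}

Let $w(x)$, $x\in\Z^2$, be independent Brownian motions in $\R^3$. We consider the system
\begin{equation}\label{dLLG}\tag{dLLG}
du=\big(\mu\,u\times\Delta u-\lambda\,u\times(u\times\Delta u)\big)dt+\sqrt{2\lambda/\beta}\;u\times\circ\,dw\quad\text{on }\Z^2,\qquad u_0\sim\nu_\beta .
\end{equation}
Its coefficients are smooth and of finite range. It therefore has a unique strong solution, which is the limit of the dynamics in which the spins outside a large box are frozen. Its generator is
\begin{equation}\label{generator}
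\mathcal LF=-\beta^{-1}\D\big((\lambda-\mu\,u\times)XF\big),\qquad XF=(X_xF)_x .
\end{equation}
By \eqref{ward}, applied to the frozen dynamics, the solution is stationary, and its time reversal solves \eqref{dLLG} with $-\mu$ in place of $\mu$.

Since \eqref{LLG} is scale invariant, its finite difference approximation with mesh $1/L$ is $(t,y)\mapsto u_{L^2t}(Ly)$, with the same value of $\beta$. For a Schwartz function $\varphi$ we put
\[
u^L_t(\varphi):=L^{-2}\sum_{x\in\Z^2}\varphi(x/L)\,u_{L^2t}(x).
\]

\begin{definition}
Let $\theta<1$ and $n\in\Sp$, and let $W$ be a cylindrical Wiener process on $L^2(\R^2;\R^3)$. The \emph{stationary solution} of
\begin{equation}\label{limit}
dY=(\lambda+\mu\,n\times)\Delta Y\,dt+\sqrt{2\lambda(1-\theta)}\;n\times dW
\end{equation}
is the $n^\perp$-valued Gaussian process $Y_t=\sqrt{2\lambda(1-\theta)}\int_{-\infty}^te^{(t-r)(\lambda+\mu n\times)\Delta}\,n\times dW_r$. It is defined on test functions of mean zero.
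\end{definition}

\begin{theorem}[Weak coupling limit]\label{thm:main}
Fix $\lambda>0$ and $\mu\in\R$. Let $L,\beta\to\infty$ in such a way that $\log L/(2\pi\beta)\to\theta\in(0,\infty]$, and let $n$ be uniformly distributed on $\Sp$. The following limits hold jointly, in the sense of finite-dimensional distributions in $(t,\varphi)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For Schwartz functions $\varphi$,
\[
u^L_t(\varphi)\longrightarrow(1-\theta)_+\,n\int_{\R^2}\varphi .
\]
\item If $\theta<1$, then $\sqrt\beta\,u^L_t(\varphi)\to Y_t(\varphi)$ for Schwartz functions $\varphi$ of mean zero. Conditionally on $n$, the process $Y$ is the stationary solution of \eqref{limit}.
\end{enumerate}
\end{theorem}

The second result concerns \eqref{dLLG} itself and involves no rescaling.

\begin{theorem}[Space-time correlations]\label{thm:corr}
For every $\lambda>0$ and $\mu\in\R$,
\[
\lim_{\beta\to\infty}\ \sup_{t\ge0,\ x\in\Z^2}\ \bigg|\E\big[u_0(0)\cdot u_t(x)\big]-\Big(1-\frac{\log(1+|x|+\sqrt t)}{2\pi\beta}\Big)_+^2\bigg|=0 .
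\]
\end{theorem}

In particular, the autocorrelation of a spin reaches a value $c\in(0,1)$ at time $\exp((4\pi(1-\sqrt c)+o(1))\beta)$, and it is $o(1)$ from time $e^{4\pi\beta}$ on.

\begin{remark}
The lattice cut-off and the equilibrium initial condition are essential to our method. We do not treat a mollified noise, nor initial data with a non-constant macroscopic profile. At $\theta=1$ we only prove that $u^L$ tends to zero. In view of \cite{OA2}, a finer tuning of $\beta$ should produce a non-Gaussian dynamics there, and this remains open.
\end{remark}

\section{A priori estimates}\label{sec:apriori}

This section and the next one only involve the measure $\nu_\beta$.

\subsection{A filtration indexed by the scale}

We fix a sequence $\beta\to\infty$ and a free ultrafilter on it, and from now on all limits in $\beta$ are taken along this ultrafilter. Both are arbitrary, so this suffices to prove ordinary convergence. A limit statement which holds for every sequence of values of a parameter holds uniformly in that parameter, as one sees by choosing a nearly worst value for each $\beta$.

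A \emph{variable} is a sequence $f=(f_\beta)$ of functions of the spins which is bounded in $L^p(\nu_\beta)$ for all $p<\infty$. Variables are random variables on the ultraproduct (Loeb) probability space, with expectation $\bE f=\lim\E f_\beta$, and they are dense in its $L^2$ space. Identities between variables are meant almost surely on that space.

Given a sequence $r\ge1$, let $\G_{[r]}$ be the $\sigma$-algebra of events which are invariant under all translations of size $O(r)$. The conditional expectation is given by
\begin{equation}\label{ergodic}
\bE_{[r]}f=\lim_{n\to\infty}A_{nr}f\quad\text{in }L^2 .
\end{equation}
Indeed, the right hand side converges by dominated convergence for the limit of the spectral measures of $f_\beta$, rescaled by $r$. The limit is invariant, and $A_{nr}$ is self-adjoint and fixes invariant vectors.

A \emph{block variable} of scale $r$ is a $\G_{[r]}$-measurable $L^2$-limit of variables which depend only on the spins at distance $O(r)$ from the origin. By \eqref{ergodic}, $\bE_{[r]}$ maps every $L^2$-limit of such local variables to a block variable.

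\begin{lemma}\label{lem:sym}
Block variables are invariant under the four reflections in \ref{RP}.
\end{lemma}

\begin{proof}
If $f$ is a block variable, then so is $g=f-\vartheta f$. Translating its local approximations, we see that $g$ is a limit of variables supported in a half-plane. Hence $0\le\bE[g\,\vartheta g]=-\bE g^2$.
\end{proof}

We set
\[
\ell_\sigma=e^{2\pi\beta\sigma},\qquad M_\sigma=1-\sigma,\qquad\G_\sigma=\G_{[\ell_\sigma]},\qquad\bE_\sigma=\bE_{[\ell_\sigma]},
\]
and we say \emph{level $\sigma$} for scale $\ell_\sigma$. The family $\G_\sigma$ decreases with $\sigma$. For a vector-valued $f$ and $\sigma<\tau$ we define
\[
V_{\sigma,\tau}(f):=\frac{1}{\tau-\sigma}\,\bE_\tau\big[(\bE_\sigma f-\bE_\tau f)^{\otimes2}\big].
\]

For a kernel $k$ of mean zero let $\|k\|_{-1}^2=\langle k,(-\Delta)^{-1}k\rangle$. Optimizing over $B$ in \ref{GD} shows that, for a unit vector $e$, the variable $e\cdot k*u$ is sub-Gaussian with variance proxy $\beta^{-1}\|k\|^2_{-1}$. In particular $\|(A_r-A_{r'})u\|_p^2\lesssim\beta^{-1}(1+|\log(r/r')|)$. It follows that the \emph{block spin} $m_\sigma:=\bE_\sigma u$ equals $A_ru$ whenever $\log r/(2\pi\beta)\to\sigma$, and that
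\begin{equation}\label{holder}
m_0=u,\qquad\|m_\sigma-m_\tau\|_p\lesssim|\sigma-\tau|^{1/2}.
\end{equation}
At finite $\beta$ we represent $m_\sigma$ by $A_{\ell_\sigma}u$.

\begin{lemma}\label{lem:linear}
Let $\sigma<\tau$ and $|\hat k(p)|\lesssim\min(1,\ell_\tau|p|,(\ell_\sigma|p|)^{-1})$. Then $k*u$ is $\G_\sigma$-measurable, $\bE_\tau[k*u]=0$, and for unit vectors $e$
\[
\bE_\tau(e\cdot k*u)^2\le\lim\beta^{-1}\|k\|_{-1}^2,\qquad\bE_\tau|k*u|^4\lesssim(\tau-\sigma)^2 .
\]
In particular $V_{\sigma,\tau}(u)\le1$.
\end{lemma}

\begin{proof}
The first two claims follow from the sub-Gaussian bound. Let $Q$ be the average of $(e\cdot k*u(x))^2$ over a box of side $\ell_\tau$. It is the squared norm of a random vector whose Laplace transform is dominated by that of a centred Gaussian vector. The covariance $\Sigma$ of the latter has trace $\beta^{-1}\|k\|_{-1}^2$ and operator norm $O(1/\beta)$. Integrating the Laplace transform against a Gaussian gives $\E e^{tQ}\le\det(1-2t\Sigma)^{-1/2}$, so that $\bE e^{tQ}\le e^{t\lim\tr\Sigma}$ for all $t>0$. Hence $Q\le\lim\tr\Sigma$ almost surely. Since $\bE_\tau Q=\bE_\tau(e\cdot k*u)^2$, the first inequality follows.

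Now apply it to the increments of the martingale $\bE_\varsigma[k*u]=A_{\ell_\varsigma}k*u$ along a partition of $[\sigma,\tau]$. Their conditional variances add up to $O(\tau-\sigma)$, and the sum of their fourth moments vanishes with the mesh of the partition. The conditional Burkholder-Rosenthal inequality gives the second inequality.
\end{proof}

The next bound allows us to test the current against random forms.

\begin{lemma}\label{lem:pairing}
For every random form $f$ and every $r\ge1$,
\[
\|\langle f,J\rangle\|_p\lesssim\beta^{-1/2}\sum_x\big(r^{-1}\|f(x)\|_{2p}+r\|\nabla^2f(x)\|_{2p}\big).
\]
If $f$ is stationary, the same bound without the sum holds for $|\E[f\cdot J]|$.
\end{lemma}

\begin{proof}
With $r_k=2^{-k}r$ we have
\[
\langle f,J\rangle=\langle A_rf,A_rJ\rangle+\sum_{k\ge0}\big\langle(A_{r_{k+1}}-A_{r_k})f,(A_{r_{k+1}}+A_{r_k})J\big\rangle .
\]
The kernels are even, so the difference acting on $f$ is bounded by $r_k^2$ times an average of $|\nabla^2f|$. Moreover $\|A_{r_k}J\|_{2p}\lesssim\beta^{-1/2}r_k^{-1}$ by \ref{GD}.
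\end{proof}

\subsection{Monotonicity in the scale}

We start with a lattice analogue of the relativistic spectral condition. Let $\vartheta$ be the reflection $x_1\mapsto-x_1$.

\begin{lemma}\label{lem:spectral}
Let $F$ be a bounded real function of finitely many spins in $\{x_1\ge0\}$. There is a positive measure $\rho$ on $[-1,1]\times[-\pi,\pi]$, of mass at most $\E F^2$, such that
\[
\E[\vartheta F\;F(x)]=\int s^{x_1}e^{iqx_2}\,\rho(ds,dq)\quad(x_1\ge0),\qquad 2|s\sin q|\le1-s^2\quad\rho\text{-a.e.}
\]
\end{lemma}

\begin{proof}
In the Hilbert space defined by \ref{RP}, the translation normal to the mirror is a self-adjoint contraction, and the parallel translation is a unitary which commutes with it. This gives the representation.

Replacing $F$ by $F(n\hat1)$ multiplies $\rho$ by $s^{2n}$, so for the last claim we may assume that $F$ is supported in $\{x_1\ge|x_2|\}$. Then $F$ and $\vartheta F$ lie on opposite sides of the diagonal $x_1+x_2=0$. Let $\tau_\pm$ be the translations by $(1,\pm1)$ and let $z=se^{iq}$. For this diagonal, $\tau_+$ is normal and $\tau_-$ is parallel. The Cauchy-Schwarz inequality in the corresponding Hilbert space gives, for every polynomial $\Pi$ with conjugate polynomial $\bar\Pi$,
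\[
\int|\Pi(z)|^2d\rho=\E\big[\vartheta F\;\Pi(\tau_+)\bar\Pi(\tau_-)F\big]\le\E F^2\,\sup_{[-1,1]}|\Pi|\,\sup_{|z|=1}|\Pi| .
\]
By approximation we may take $\Pi=\omega^{it}$, where $\omega(z)=(1+cz)/(1-cz)$, $0<c<1$ and $t\in\R$. This yields $\int e^{-2t\arg\omega}d\rho\le e^{\pi|t|/2}\E F^2$ for all $t$. Hence $|\arg\omega|\le\pi/4$ almost everywhere, which means $2c|\mathrm{Im}\,z|\le1-c^2|z|^2$. Let $c\to1$.
\end{proof}

\begin{proposition}\label{pro:mono}
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $f$ is a bounded block variable of level $s$ and $s<s'\le\sigma<\tau$, then
\[
V_{\sigma,\tau}(f)\le\bE_\tau V_{s,s'}(f).
\]
\item Let $f_\beta$ be uniformly bounded, invariant under both axis reflections, and a function of the spins at distance $O(\ell_s)$ from the origin. If $\log L/(2\pi\beta)\to\theta\in(s,\infty)$ and $\varphi\in\mathcal S_0$, then
\[
\lim\beta\,\E\Big|L^{-2}\sum_x\varphi(x/L)f(x)\Big|^2\le\|\varphi\|^2_{\dot H^{-1}}\,\bE\tr V_{s,\theta}(f).
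\]
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to treat real $f$ with $|f|\le1$. By Lemma \ref{lem:sym} and approximation, we may assume in (i) as well that $f$ is as in (ii), with range $\ell=O(\ell_s)$.

Let $w$ be a function of finitely many spins in the open first quadrant, with $|w|\le1$ and $|w(x)-w|\le|x|/R$. We allow $w=1$ and $R=\infty$. Let $W$ be the product of the four mirror images of $w$. For $\chi\in C_c^\infty(\R^2)$, even in each variable, put
\[
I_r(\chi)=\E\big[W\,f\;|rD|^2\chi(rD)f\big].
\]

\step{Step 1: one scale.} We claim that if $\psi\ge0$ is such a function, then
\begin{equation}\label{onescale}
I_r\big(-\partial_i(p_i\psi)\big)\ge-C_\psi(\ell/r+r/R),\qquad i=1,2 .
\end{equation}
Take $i=1$. The left hand side is $\sum_xr^{-2}\kappa(x/r)\E[Wff(x)]$, where $\kappa$ is the Schwartz function with $\hat\kappa=-|p|^2\partial_1(p_1\psi)$. Write $W=w'\,\vartheta w'$ with $w'$ supported in $\{x_1>0\}$, and apply Lemma \ref{lem:spectral} to $F=w'f(\ell\hat1)$. The function $\E[Wff(x)]$ is even in $x_1$, and for $x_1\ge2\ell$ it equals $\E[\vartheta F\,F(x-2\ell\hat1)]+O(|x|/R)$. Up to $O(\ell/r+r/R)$, the left hand side of \eqref{onescale} is therefore the $\rho$-integral of
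\[
\sum_xr^{-2}\kappa(x/r)\,s^{|x_1|}e^{iqx_2}.
\]
This sum vanishes unless $|q|\lesssim1/r$, and it is $O(1/r)$ when $s\le0$. When $s=e^{-E/r}$ and $q=p_2/r$, Lemma \ref{lem:spectral} gives $E\ge|p_2|-O(r^{-2})$. At the cost of $O(1/r)$ we may assume $E\ge|p_2|$ and replace the sum over $x_1$ by an integral. After an integration by parts, the result is
\[
\frac1{2\pi}\int\hat\kappa(p)\frac{2E}{p_1^2+E^2}\,dp_1=\frac1{2\pi}\int\psi(p)\,\frac{4Ep_1^2(E^2-p_2^2)}{(p_1^2+E^2)^2}\,dp_1\ge0 .
\]

\step{Step 2: two scales.} Let $\chi,\chi'\ge0$ have integral one, with $\chi'$ vanishing near the axes. Since $r\partial_rI_r(\chi)=I_r(\mathrm{div}(p\chi))$, estimate \eqref{onescale} allows us to lower $r$ to $Cr'$, at a total cost $O(\ell/r'+r/R)$. We have $I_{Cr'}(\chi)=I_{r'}(\tilde\chi)$, where $\tilde\chi=C^2\chi(C\cdot)$ is supported close to the origin if $C$ is large.

We pass from $\tilde\chi$ to the product of the first marginal of $\chi'$ and the second marginal of $\tilde\chi$, and from this product to $\chi'$. Each move keeps one marginal and pushes the other coordinate outwards, so each difference has the form $-\partial_i(p_i\psi)$ with $\psi\ge0$. Therefore
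\[
I_r(\chi)\le I_{r'}(\chi')+O(\ell/r'+r/R),\qquad r\ge Cr'.
\]
We also have $I_{r'}(\zeta^2)\ge-O(r'/R)$ for smooth $\zeta$, because $W$ commutes with the multipliers up to this error. Fix a radial $\chi_0$ of integral one, which is the square of a smooth function supported in an annulus. We can write $\chi_0=(1-\gamma)\chi'+\zeta^2$ with $\gamma>0$ arbitrarily small. Hence
\begin{equation}\label{twoscales}
(1-\gamma)I_r(\chi)\le I_{r'}(\chi_0)+O(\ell/r'+r/R).
\end{equation}

\step{Step 3: the limit.} With $\Theta(p)=\int_{|p'|\ge|p|}\chi_0(p')dp'$, we have
\[
(2\pi)^2\beta\int_\sigma^\tau I_{\ell_\varsigma}(\chi_0)\,d\varsigma=\E\big[Wf\,\big(\Theta(\ell_\sigma D)-\Theta(\ell_\tau D)\big)f\big].
\]
Suppose that $\sigma,\tau$ are continuity points of the monotone function $\varsigma\mapsto\bE(\bE_\varsigma f)^2$, and that $R$ has level larger than $\tau$. Then the right hand side tends to $(\tau-\sigma)\bE[WV_{\sigma,\tau}(f)]$. Averaging \eqref{twoscales} over both scales gives
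\[
\bE[WV_{\sigma,\tau}(f)]\le\bE[WV_{s_1,s_2}(f)]
\]
for continuity points $s<s_1<s_2<\sigma<\tau$. The choice $W=1$ shows that every point of $(s,\infty)$ is a continuity point. We may then let $s_1\downarrow s$ and $s_2\uparrow s'$, and allow $R$ to be of order $\ell_\tau$.

The indicator function of the event on which (i) fails is a block variable of level $\tau$. It is approximated by functions $w$ as above, obtained from local approximations by applying $A_{\ell_\tau}$ and a translation. By Lemma \ref{lem:sym} the corresponding $W$ approximate it too, and (i) follows.

For (ii), take $W=1$ and $r=L$, let $\chi$ be proportional to the symmetrization of $|\hat\varphi|^2/|p|^2$, and average \eqref{twoscales} over $r'$ only.
\end{proof}

\begin{definition}
A bounded block variable $f$ of level $s$ has \emph{rate at most} $Z$, where $Z$ is a bounded $\G_s$-measurable matrix, if $V_{\sigma,\tau}(f)\le\bE_\tau Z$ for all $s\le\sigma<\tau$.
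\end{definition}

\begin{corollary}[Chain rule]\label{cor:chain}
Let $f=m_s+d$ have rate at most $Z$, where $|d|\le\eps$ and $d$ has rate at most $\eps^2$. If $\Psi\in C_b^2(\R^3;\R^3)$, then $\Psi(f)$ has rate at most $D\Psi(f)\,Z\,D\Psi(f)^{T}+C_\Psi\eps^3$.
\end{corollary}

\begin{proof}
Let $f'=\bE_{s+\eta}f$. Taylor's formula gives
\[
V_{s,s+\eta}(\Psi(f))\le D\Psi(f')\,(\bE_{s+\eta}Z)\,D\Psi(f')^T+C\eta^{-1}\bE_{s+\eta}|f-f'|^3 .
\]
In the last term, $m_s$ contributes $O(\eta^{1/2})$ in $L^1$ by \eqref{holder}, and $d$ contributes at most $C\eps^3$. Apply Proposition \ref{pro:mono}(i) with $s'=s+\eta$, and let $\eta\to0$. This proves the claim for $\sigma>s$. The display also shows that $\bE_{s+\eta}\Psi(f)\to\Psi(f)$, which covers $\sigma=s$.
\end{proof}

\section{Renormalization of the magnetization and of the stiffness}\label{sec:ren}

We fix $\theta<1$, and constants may depend on it. We also fix $\Phi\in C_b^\infty(\R^3;\R^3)$ with $\Phi(v)=v/|v|$ for $|v|\ge M_\theta/2$. For $\sigma\le\theta$ we put
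\[
n_\sigma=\Phi(m_\sigma),\qquad \mathsf K_\sigma=M_\sigma-M_\sigma^{-1}\,m_\sigma\otimes m_\sigma .
\]
We shall prove that $|m_\sigma|=M_\sigma$. The matrix $\mathsf K_\sigma$ is then $M_\sigma P(n_\sigma)$, and it plays the role of the stiffness at level $\sigma$.

\subsection{Correctors}

A variable $Z$ is \emph{regular} at scale $r$ if for all $n$ and all multi-indices $\alpha$
\[
[\nabla^\alpha Z]_n+r^2\sup_y[X_y\nabla^\alpha Z]_n\lsa r^{-|\alpha|}.
\]
Regularity is preserved by products and by functions in $C_b^\infty$. If $f$ is a variable with $[f]_n\lsa1$ for all $n$, then $A_rf$ is regular at scale $r$.

A \emph{test form} of level $\tau$ is a form $B(x)=Z(x)a(x)$. Here $Z$ is a matrix-valued variable, regular at level $\tau$, and $a$ is deterministic, vector-valued and summable, with $\|a\|\lesssim1$ and $\|\nabla^\alpha a\|\lsa\ell_\tau^{-|\alpha|}$. Such a $Z$ is $\G_\sigma$-measurable for $\sigma<\tau$. By stationarity, if $H$ is a matrix-valued variable, then $\lim\E\langle B,HB\rangle$ depends only on $\bE_\sigma H$.

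For a form $B$ and a rotation field $g$, we set
\[
Q(B,g):=\E\langle B,KB\rangle+2\E\langle B,X_gJ\rangle+\beta^{-1}\E(\D g)^2 .
\]

\begin{definition}
A \emph{corrector} of level $\sigma$ is a finite sum $\fg=\sum_\alpha\fg_\alpha\nabla^\alpha$, mapping forms to rotation fields, whose stationary coefficients satisfy $[\fg_\alpha]_n\lsa\ell_\sigma^{1+|\alpha|}$. It has \emph{excess} $\eps$ if for every test form $B$ of level larger than $\sigma$
\[
\lim Q(B,\fg B)\le\lim\E\langle B,(\mathsf K_\sigma+\eps)B\rangle .
\]
For a rotation field $h$, we write $h^\fg=h+\fg\nabla h$.
\end{definition}

Suppose that $h$ is a deterministic scalar function times a fixed vector, and that $\nabla h$ is a test form of level larger than $\sigma$. Then \eqref{ward} and \eqref{isometry} give
\begin{equation}\label{score}
\beta^{-1}\E(\D h^\fg)^2=Q(\nabla h,\fg\nabla h)\le\E\langle\nabla h,(\mathsf K_\sigma+\eps)\nabla h\rangle+o(1).
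\end{equation}
Thus $h^\fg$ is very close to $h$, but its divergence has a smaller variance. Random fields $h$ are handled with the following lemma.

\begin{lemma}\label{lem:cross}
Let $g'=\fg B$, where $\fg$ has level $\sigma$ and $B$ has level $\tau>\sigma$. Let $g=Za$ be a rotation field, with $Z$ stationary and $a$ deterministic. Assume that $\nabla g$ is a test form of level $\tau$ and that $[X_0Z]_1\|a\|\lsa\ell_\tau^{-1}$. Then $\beta^{-1}\E[\D g\,\D g']-\E\langle\nabla g,X_{g'}J\rangle$ is negligible.
\end{lemma}

\begin{proof}
We write $\E[\D g\,\D g']=\E X_{g'}\D g$. The difference in the statement is then
\[
\E\langle X_{g'}\nabla g,J\rangle-\beta^{-1}\E\sum_xX_{g'}X_x\cdot g(x).
\]
We have $\sum_y\|g'(y)\|_\infty^2\lsa\ell_\sigma^2$. By stationarity and Young's convolution inequality, the second term is $\lsa\ell_\sigma/\ell_\tau$, and $\sum_x\|\nabla^\alpha X_{g'}\nabla g(x)\|_\infty\lsa\ell_\sigma\ell_\tau^{-|\alpha|}$. Lemma \ref{lem:pairing} with $r=\ell_\tau$ shows that the first term is $\lsa\ell_\sigma/\ell_\tau$ too.
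\end{proof}

Fix a smooth radial function $k$, supported in the disc of radius $\frac12$, with $\int k^2=1/(2\pi)$. On $\Z^2$ we define
\[
k_r=r^{-1}k(\cdot/r),\qquad\psi_r=k_r*k_r,\qquad U^r_j(x)=\tfrac12\big(\psi_r(x+\hat\jmath)-\psi_r(x-\hat\jmath)\big).
\]
The kernel $U^r_j$ is odd, and by \ref{GD}
\begin{equation}\label{Ubound}
\|\nabla^\alpha U^r*u\|_p\lesssim\beta^{-1/2}r^{1-|\alpha|}.
\end{equation}
Let $\Gamma=e^{\sqrt\beta}$.

\begin{lemma}\label{lem:current}
Let $r$ have positive level, and let $w$ be an $\R^3$-valued variable, regular at scale $\Gamma r$. Put $H_{ij}=\beta\,\overline{(U_j^r*u)}_i\times J_i$. Then
\[
\lim\E[w\cdot H_{ij}]=\frac{\delta_{ij}}{2\pi}\,\bE[w\cdot u].
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:pairing} and \eqref{Ubound}, $A_rH_{ij}$ is a variable, it is unchanged by unit translations, and $\E[w\cdot(H_{ij}-A_rH_{ij})]$ is negligible. The reflections act on $A_rH$ as on a tensor with two indices. Since $w$ is $\G_{[r]}$-measurable, Lemma \ref{lem:sym} applied to $\bE_{[r]}A_rH$ shows that the limit is a multiple of $\delta_{ij}$.

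To compute the trace, let $f=w\times(\psi_r*u)$. By \eqref{ward} and stationarity, $\beta\,\E[\nabla f\cdot J]=\E[X_0\cdot f]$. On both sides, the terms in which $w$ is differentiated are $\lsa\Gamma^{-1}$. On the left this follows from Lemma \ref{lem:pairing}. Up to negligible errors, what remains is $\sum_i\E[w\cdot H_{ii}]$ on the left and $2\psi_r(0)\E[w\cdot u]$ on the right. Finally $\psi_r(0)\to1/(2\pi)$.
\end{proof}

\subsection{One window of scales}\label{ss:window}

Let $\delta$ be small and let $0\le\sigma<\sigma'=\sigma+\delta\le\theta$. In this subsection we write
\[
\eps=\sqrt\delta,\quad\eta=\delta^3,\quad\delta'=\delta-2\eta,\quad M=M_\sigma,\quad\varpi=m_\sigma-m_{\sigma'},
\]
and $m',n',P',\bE'$ stand for $m_{\sigma'},n_{\sigma'},P(n_{\sigma'}),\bE_{\sigma'}$. Constants in estimates that hold after the limit in $\beta$ do not depend on $\delta$. We assume that
\begin{equation}\label{length}
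\big||m_\sigma|-M\big|\le\eps .
\end{equation}
By Lemma \ref{lem:linear} this implies $|m'|=M+O(\eps)$ and $\bE'\mathsf K_\sigma=MP'+O(\eps)$.

All integrals in $dr/r$ below run over $[\ell_{\sigma+\eta},\ell_{\sigma'-\eta}]$. We introduce the truncated Green function and its gradient,
\[
G=\int\psi_r\,\frac{dr}r,\qquad U=\int U^r\,\frac{dr}r .
\]
The symbol $|p|^2\hat G(p)$ is bounded. It tends to one when $1/|p|$ is well inside the range of integration, and to zero well outside. Hence $\beta^{-1}G(0)$, $\beta^{-1}\|\nabla G\|^2$ and $\beta^{-1}\|U\|^2$ all tend to $\delta'$. Error terms will carry a power of one of the negligible ratios $\ell_\sigma/\ell_{\sigma+\eta}$ and $\ell_{\sigma'-\eta}/\ell_{\sigma'}$.

\begin{lemma}[Lower bound]\label{lem:lower}
Let $\fg$ be a corrector of level $\sigma$ with excess $2\eps$. Then $V_{\sigma,\sigma'}(u)\ge MP'-O(\eps)$. If in fact
\begin{equation}\label{cov}
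V_{\sigma,\sigma'}(u)=MP'+O(\eps),
\end{equation}
then the vector $S$ with components $S^a=\beta^{-1}\D(Ge_a)^\fg$ satisfies $\lim\E|S-n'\times\varpi|^2\lesssim\delta\eps$.
\end{lemma}

\begin{proof}
Let $Z,Z'$ be bounded vector-valued variables, regular at level $\sigma'$. Put $h(x)=\beta^{-1/2}G(x)Z(x)$ and $S_Z=\beta^{-1/2}\D h^\fg$. The form $\nabla h$ is a test form of level $\sigma+\eta$.

In \eqref{isometry} for $h$, the last two terms are negligible, because $\|X_yZ\|_\infty\lsa\ell_{\sigma'}^{-2}$ and $\sum|G|\lsa\ell_{\sigma'-\eta}^2$. The term containing $J$ is negligible as well. Indeed $\nabla_ih\times\bar h_i=\beta^{-1}G\,G(\cdot+\hat\imath)\,\nabla_iZ\times Z$, and Lemma \ref{lem:pairing} applies with $r=\ell_{\sigma'-\eta}$. Together with Lemma \ref{lem:cross}, this gives
\[
\lim\E S_Z^2=\lim Q(\nabla h,\fg\nabla h)\le\delta'\,\bE[Z\cdot(\mathsf K_\sigma+2\eps)Z].
\]
Next we compute $\E[S_Z\,Z'\cdot\varpi]$ by \eqref{ward}. The field $\fg\nabla h$ is uniformly negligible, and so are $X_hZ'$ and $X_hm'$. Only $X_hm_\sigma$ remains, so that
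\[
\lim\E[S_Z\,Z'\cdot\varpi]=\delta'\,\bE[Z'\cdot(Z\times m_\sigma)].
\]
Consequently
\begin{equation}\label{bogoliubov}
0\le\lim\E(S_Z-Z'\cdot\varpi)^2\le\bE(Z'\cdot\varpi)^2-2\delta'\,\bE[Z'\cdot(Z\times m_\sigma)]+\delta'\,\bE[Z\cdot(\mathsf K_\sigma+2\eps)Z].
\end{equation}

Take $Z'=we$ and $Z=n'\times Z'$, where $e$ is a unit vector and $w$ is a $C_b^\infty$ function of $m'$ and $A_{n\ell_{\sigma'}}(\varpi^{\otimes2})$. By \eqref{ergodic} and bounded convergence, the right hand side of \eqref{bogoliubov} stays nonnegative when $w$ is any bounded measurable function of $m'$ and $V=V_{\sigma,\sigma'}(u)$. It then equals $\delta\,\bE[w^2(e\cdot(V-MP')e+O(\eps))]$, which proves the first claim. For the second claim, take $Z=e_a$ and $Z'=e_a\times n'$ in \eqref{bogoliubov}.
\end{proof}

Averaging $\mathsf K_\sigma$ over the window creates a stiffness $2\delta$ for twists about $n'$. The next lemma removes it.

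\begin{lemma}[Next corrector]\label{lem:next}
Assume \eqref{cov}, and let $\fg$ be a corrector of level $\sigma$ with excess $\eps_0\le2\eps$. Then there is a corrector of level $\sigma'$ with excess $\eps_0+O(\delta\eps)$.
\end{lemma}

\begin{proof}
Given a test form $B$ of level larger than $\sigma'$, we set
\[
b_j=M^{-2}B_j\cdot m',\qquad g=-\sum_jb_j\,U_j*u,\qquad\tilde B=B+\nabla g,\qquad\fg'B=g+\fg\tilde B .
\]
By the Leibniz rule, $\tilde B$ is a test form of level $\sigma+\eta$ and $\fg'$ is a corrector of level $\sigma'$. Since $U(0)=0$, the derivative $X_xg(x)$ only acts on $b$. Hence Lemma \ref{lem:cross} applies, and the last term of \eqref{isometry} is negligible. Using \eqref{XJ} we find
\begin{equation}\label{split}
Q(B,\fg'B)=Q(\tilde B,\fg\tilde B)+\beta^{-1}\E\sum_{x,y,a,c}X_y^ag^c(x)X_x^cg^a(y)+\E\langle2B+\nabla g,\bar g\times J\rangle+o(1).
\end{equation}
We write $\simeq$ for equality of the limits up to $O(\delta\eps)\lim\E\|B\|^2$. We also put $N_\parallel=\E\|n'\cdot B\|^2$ and $N_\perp=\E\|P'B\|^2$.

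\step{Step 1: the first term.} Up to a negligible error, $\nabla_ig=\sum_jb_jR_{ij}$ with $R_{ij}=-\nabla_iU_j*u$. By Lemma \ref{lem:linear}, the variables $\varpi$ and $R_{ij}$ are centred given $\G_{\sigma'}$, with conditional fourth moments $O(\delta^2)$, and $\bE'|\sum_iR_{ii}-\varpi|^2\lesssim\eta$. The difference $\sum_{i,j}R_{ij}^{\otimes2}-(\sum_iR_{ii})^{\otimes2}$ is, up to negligible terms, the lattice divergence of a field of size $\lsa\ell_{\sigma'-\eta}$. It is therefore annihilated by $\bE'$. With Lemma \ref{lem:sym} and \eqref{cov} we obtain
\[
\bE'[R_{jk}\otimes\varpi]=\tfrac12\delta_{jk}\,\delta MP'+O(\delta\eps),\qquad\sum_i\bE'[R_{ij}\otimes R_{ik}]=\tfrac12\delta_{jk}\,\delta MP'+O(\delta\eps).
\]
We expand $m_\sigma\cdot\tilde B=m'\cdot B+(\varpi\cdot B+m'\cdot\nabla g)+\varpi\cdot\nabla g$. Terms of order three and four in $(\varpi,R)$ contribute $O(\delta^{3/2})$, so
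\[
\E\|\tilde B\|^2\simeq\E\|B\|^2+\delta M^{-1}N_\parallel,\qquad\E\|m_\sigma\cdot\tilde B\|^2\simeq\E\|m'\cdot B\|^2+\delta MN_\perp+2\delta MN_\parallel .
\]
On the other hand, $\mathsf K_{\sigma'}=M-M^{-1}m'\otimes m'-\delta P'-2\delta\,n'\otimes n'+O(\delta\eps)$. Hence the first term of \eqref{split} is asymptotically at most
\[
\E\langle\tilde B,(\mathsf K_\sigma+\eps_0)\tilde B\rangle\simeq\E\langle B,(\mathsf K_{\sigma'}+\eps_0)B\rangle+\delta N_\parallel .
\]

\step{Step 2: the second term.} The contributions in which $b$ is differentiated are negligible, by Young's inequality as in Lemma \ref{lem:cross}. So is the error made by replacing $b(y)$ with $b(x)$. The kernel $U$ is odd and $\sum_{a,c}(e_a\times v)^c(e_c\times v')^a=-2v\cdot v'$, so we are left with
\[
2\,\E\sum_{x,i,j}b_ib_j\,u\cdot(q_{ij}*u),\qquad q_{ij}=\beta^{-1}U_iU_j .
\]
The kernel $q_{ij}$ has $\ell^1$ norm $O(\delta)$, and its mass tends to $\frac12\delta_{ij}\delta'$. It is smooth at scale $\ell_{\sigma+\eta}$ and has range $O(\ell_{\sigma'-\eta})$. We may thus replace both factors $u$ by $m_\sigma=m'+\varpi$, and we get $\bE'[u\cdot(q_{ij}*u)]=\frac12\delta_{ij}\delta M^2+O(\delta\eps)$. The second term of \eqref{split} is therefore $\simeq\delta N_\parallel$.

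\step{Step 3: the third term.} Write $g=\int g_r\,dr/r$ according to the definition of $U$, and let $g_{>r}$ be the part of the integral above $r$. The exact rule $\nabla(f\times h)=\nabla f\times\bar h+\bar f\times\nabla h$ gives
\[
\nabla g\times\bar g=\int\Big(2\,\nabla g_{>r}\times\bar g_r+\nabla(g_r\times g_{>r})\Big)\frac{dr}r .
\]
By \eqref{ward}, $\beta\,\E\langle\nabla(g_r\times g_{>r}),J\rangle=\E\sum_xX_x\cdot(g_r\times g_{>r})(x)$. This is negligible, again because $U^r(0)=0$. The third term of \eqref{split} is thus
\[
2\int\E\langle B+\nabla g_{>r},\bar g_r\times J\rangle\,\frac{dr}r+o(1).
\]
By Lemma \ref{lem:pairing} and \eqref{Ubound}, replacing $g_{>r}$ with $g_{>\Gamma r}$ changes the integrand by $O(\beta^{-5/4})$. This is harmless, since $\int dr/r=2\pi\beta\delta'$. Lemma \ref{lem:current} now applies, uniformly in $r$, and the integrand equals
\[
-\frac1{2\pi\beta}\,\E\sum_{x,i}b_i\,(B+\nabla g_{>\Gamma r})_i\cdot u+o(\beta^{-1}).
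\]
By Lemma \ref{lem:linear}, $\nabla g_{>\Gamma r}$ contributes $O(\eps)\E\|B\|^2$ to the last expectation. Hence the third term is $\simeq-2\delta N_\parallel$.

The multiples of $N_\parallel$ found in the three steps cancel, and the lemma follows.
\end{proof}

\subsection{The induction over scales}

\begin{theorem}\label{thm:static}
For every $s\in[0,\theta]$ the following hold.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item\label{P1} One has $|m_s|=M_s$, and $m_s$ has rate at most $M_sP(n_s)$.
\item\label{P2} There are correctors of level $s$ with arbitrarily small excess.
\end{enumerate}
Moreover, \eqref{cov} holds for every small window $[\sigma,\sigma+\delta]\subset[0,\theta]$.
\end{theorem}

\begin{proof}
For $s=0$, the spin $u=\Phi(u)$ has rate at most $1$ by Lemma \ref{lem:linear}, hence at most $P(u)$ by Corollary \ref{cor:chain}. Since $K_i=\mathsf K_0$ in the limit, the corrector $\fg=0$ has excess zero.

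We now show that \ref{P1} and \ref{P2} at $s$ imply the same properties at $s+t\le\theta$, for all $t\le t_0(\theta)$. Let $\delta=t/N$, $\eps=\sqrt\delta$ and $\sigma_j=s+jδ$, and write $j$ for the index $\sigma_j$. We renormalize the length of the block spin after each window:
\[
f^0=m_s,\qquad f^{j+1}=M_{j+1}\Phi(\bE_{j+1}f^j).
\]
We claim that there are constants $C_1,C_2$ such that, with $\eps_j=\eps(1+C_2j\delta)$ and for $N$ large, the following hold for all $j\le N$:
\begin{enumerate}[label=(\alph*)]
\item $|f^j|=M_j$, and $f^j$ has rate at most $M_jP(f^j)+\eps_j$;
\item the variables $\rho^i=f^i-\bE_if^{i-1}$ satisfy $|\rho^i|\le C_1\delta\eps$ for $1\le i\le j$;
\item there is a corrector of level $\sigma_j$ with excess $\eps_j$.
\end{enumerate}
We take $t_0\le1$ such that $C_2t_0\le1$ and $3C_1\sqrt{t_0}\le1$. The implicit constants below then do not depend on $C_1,C_2$. The claim is true for $j=0$. Assume it for some $j<N$, and use the notation of Section \ref{ss:window} for the window $[\sigma_j,\sigma_{j+1}]$.

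\step{Step 1: comparison with the block spin.} Let $d=f^j-m_j=\sum_{i\le j}\bE_j\rho^i$. By (b) we have $|d|\le\eps$, which gives \eqref{length}. Each $\rho^i$ is a block variable of level $\sigma_i$, so Proposition \ref{pro:mono}(i) yields
\[
V_{j,j+1}(\rho^i)\le\frac{(C_1\delta\eps)^2}{\max(1,j-i)\,\delta}.
\]
Summing the square roots, we get $V_{j,j+1}(d)\le(3C_1\sqrt t\,\eps)^2\le\eps^2$. By the same proposition, $\bE'd$ has rate at most $\eps^2$.

\step{Step 2: the covariance.} By Step 1, $V_{j,j+1}(f^j)$ and $V_{j,j+1}(u)$ differ by $O(\eps)$. Since $\bE'|f^j-m'|^2\lesssim\delta$, property (a) bounds the former above by $MP'+O(\eps)$. Lemma \ref{lem:lower} and (c) bound the latter below by $MP'-O(\eps)$. Hence both equal $MP'+O(\eps)$, and \eqref{cov} holds. Lemma \ref{lem:next} gives (c) at rank $j+1$, provided $C_2$ is large.

\step{Step 3: the length and the rate.} Let $f'=\bE'f^j$. Then
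\[
|f'|^2=M^2-\delta\tr V_{j,j+1}(f^j)=M_{j+1}^2+O(\delta\eps).
\]
This proves $|f^{j+1}|=M_{j+1}$, and it proves (b) provided $C_1$ is large. It also shows that $M_{j+1}D\Phi(f')=(1+O(\delta\eps))P(f')$. The variable $f'$ has rate at most $M\,\bE'P(f^j)+\eps_j$, and
\[
M\,P(f')\,\bE'[P(f^j)]\,P(f')=MP(f')-\delta M^{-1}P(f')V_{j,j+1}(f^j)P(f')=M_{j+1}P(f')+O(\delta\eps).
\]
Since $\eps^3=\delta\eps$, Corollary \ref{cor:chain} gives (a) at rank $j+1$. The claim is proved.

Finally $|f^N-m_{s+t}|\le\eps$. Letting $N\to\infty$ in (a) and (c), we obtain \ref{P1} and \ref{P2} at $s+t$. The last assertion of the theorem is Step 2 with $s=\sigma$ and $j=0$.
\end{proof}

\section{The weak coupling limit}\label{sec:dyn}

Until the proof of Theorem \ref{thm:main}, we assume that $\log L/(2\pi\beta)\to\theta\in(0,1)$. For $\varphi\in\mathcal S_0$ we put $\varphi_L=L^{-1}\varphi(\cdot/L)$, which is bounded in $\ell^2$. For a rotation field $g$ we put $\|g\|_*^2=\E\|u\times g\|^2$.

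\subsection{Time averages of divergences}

The following estimate is the forward-backward martingale argument of Lyons and Zheng \cite{LZ}.

\begin{lemma}\label{lem:LZ}
For every rotation field $g$ and every smooth function $F$,
\[
\E\Big|\int_0^t\beta^{-1/2}L\,\D g(u_{L^2r})\,dr\Big|^2\le\frac{2t}\lambda\|g\|_*^2,\qquad\E|F(u_t)-F(u_0)|^2\lesssim\frac t\beta\,\E\|XF\|^2 .
\]
\end{lemma}

\begin{proof}
The component of $g$ along $u$ affects neither $X_g$ nor $\D g$, so we may assume $g\perp u$. By It\^o's formula,
\[
\int_0^t\langle g,u\times\circ\,du\rangle=N_t-\frac\lambda\beta\int_0^t\D g\,dr-\mu\int_0^t\langle g,\Delta u\rangle\,dr,
\]
where $N$ is a martingale with $\E N_t^2=2\lambda\beta^{-1}t\|g\|_*^2$. Under time reversal, the left hand side and $\mu$ both change sign. Adding the two identities expresses $2\lambda\beta^{-1}\int_0^t\D g\,dr$ as the sum of two such martingales. After rescaling time, this is the first bound. The second follows from it, from It\^o's formula and from \eqref{generator}.
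\end{proof}

\subsection{Rotations about the block spin}

\begin{proposition}\label{pro:null}
Let $\sigma<\theta$, and let $c$ be a bounded real variable, regular at level $\sigma$. For every $\gamma>0$ there are rotation fields $W$ such that
\[
\D W=0\qquad\text{and}\qquad\lim\|\varphi_L\,c\,n_\sigma-W\|_*\le\gamma .
\]
\end{proposition}

\begin{proof}
For $\sigma=0$ we take $W=0$. Otherwise we split $[0,\sigma]$ into windows $[\sigma_j,\sigma_{j+1}]$ of length $\delta$. In each window we use the notation of Section \ref{ss:window}, and a corrector $\fg$ of level $\sigma_j$ with excess $\eps$. By \ref{P1},
\begin{equation}\label{telescope}
M(n_{\sigma_j}-n')=\varpi-\delta n' .
\end{equation}

\step{Step 1: a field with zero divergence.} For rotation fields $h,h'$ and a smooth function $F$, let
\[
W[F;h,h']=(F\,\D h-X_hF)\,h'-(F\,\D h'-X_{h'}F)\,h-F\,[h,h'].
\]
Since $F\,\D h-X_hF=\D(Fh)$, formulas \eqref{ward} and \eqref{bracket} give $\E[X_{W[F;h,h']}F']=0$ for every smooth $F'$. This field therefore has zero divergence. We put $\zeta=\varphi_Lcn'$ and $h_a=(k_r(\cdot-z)e_a)^\fg$, and we define
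\[
W_j=\beta^{-1}\int\sum_{z\in\Z^2}\ \sum_{(a,b,d)}W[\zeta^d(z);h_a,h_b]\,\frac{dr}r ,
\]
where $(a,b,d)$ runs over the cyclic permutations of $(1,2,3)$.

\step{Step 2: its leading part.} A value $W_j(y)$ involves $O(r^2)$ points $z$ for each $r$. We have $|h_a|\lesssim1/r$, and $\|\D h_a\|_2\lsa1/r$ by \eqref{score}, so the main terms are $\lsa r^{-2}$ times the local size of $\varphi_L$. Compared with this, each of the following operations causes a negligible error:
\begin{itemize}
\item dropping the corrector from $h_a$ outside $\D$, and dropping $X_{h_a}h_b$, because $[\fg\nabla(k_re_a)(y)]_1\lsa\ell_{\sigma_j}r^{-2}$;
\item dropping $X_{h_a}\zeta(z)$, because $|X_{h_a}(cn')|\lsa r\,\ell_{\sigma_{j+1}}^{-2}$;
\item replacing $\zeta(z)$ by $\zeta(y)$, because $\zeta$ varies at scale $\ell_{\sigma_{j+1}}$.
\end{itemize}
Recall that $k_r*k_r=\psi_r$, that $\beta^{-1}G(0)\to\delta'$, and that \eqref{bracket} contains the term $-h_a\times h_b$. With the vector $S$ of Lemma \ref{lem:lower}, we obtain
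\[
\lim\big\|W_j-\varphi_Lc\,(n'\times S+\delta'n')\big\|_*=0 .
\]

\step{Step 3: summation over the windows.} Let $W=\sum_jW_j/M_{\sigma_j}$. The field $\varphi_Lcu$ has zero seminorm, and $\varpi$ differs from $\tilde\varpi=m_{\sigma_j+\eta}-m_{\sigma_{j+1}-\eta}$ by $O(\delta^{3/2})$ in $L^2$. Summing \eqref{telescope}, we find
\[
\lim\|\varphi_Lcn_\sigma-W\|_*\lesssim\lim\Big\|\sum_j\rho_j\Big\|_2+\sqrt\delta,\qquad\rho_j=M_{\sigma_j}^{-1}c\,(\tilde\varpi+n'\times S).
\]
By Lemma \ref{lem:lower} and \eqref{cov}, $\lim\|\rho_j\|_2^2\lesssim\delta^{3/2}$.

The $\rho_j$ are asymptotically orthogonal. Indeed, in the limit $S$ and $\tilde\varpi$ are fixed by $A_{\ell_{\sigma_j}}$ and annihilated by $A_{\ell_{\sigma_{j+1}-\eta/2}}$. For $S$ this follows from \eqref{score}, as the averaging acts on the kernel $G$. Both operators commute with multiplication by $c$ and $n'$ up to negligible errors. The $\rho_j$ thus have asymptotically disjoint spatial spectra, and $\lim\|\sum_j\rho_j\|_2^2\lesssim\sqrt\delta$. It remains to choose $\delta$ small.
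\end{proof}

\subsection{The martingale problem}

Let $Y(\varphi)=\beta^{1/2}L^{-1}\sum_x\varphi_L(x)u(x)$, so that its value at time $L^2t$ is $Y_t(\varphi)=\sqrt\beta\,u_t^L(\varphi)$. Let $n=\Phi(A_Lu)$, evaluated at the origin. By \ref{GD} and Lemma \ref{lem:LZ},
\begin{equation}\label{tight}
\lim\|Y(\varphi)\|_p\lesssim\|\varphi\|_{\dot H^{-1}},\qquad\lim\|Y_t(\varphi)-Y_r(\varphi)\|_2^2\lesssim|t-r|\,\|\varphi\|_{L^2}^2 .
\end{equation}
The same lemma gives $\E|A_Lu_{L^2t}-A_Lu_0|^2\lesssim t/\beta$. In the limit it is therefore irrelevant at which macroscopic time $n$ is evaluated.

\begin{proposition}\label{pro:mart}
One has $\lim\|n\cdot Y(\varphi)\|_2=0$ for $\varphi\in\mathcal S_0$. Moreover, for every $\gamma>0$ there are continuous $\R^3$-valued martingales $N(\varphi)$, starting from zero, such that
\begin{gather*}
\lim\Big\|Y_t(\varphi)-Y_0(\varphi)-\int_0^t(\lambda+\mu\,n\times)Y_r(\Delta\varphi)\,dr-N_t(\varphi)\Big\|_2\le C\gamma,\\
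\lim\Big\|\langle N(\varphi),N(\varphi')\rangle_t-2\lambda(1-\theta)\,t\,P(n)\int\varphi\varphi'\Big\|_1\le C\gamma .
\end{gather*}
Here $C$ depends on $t$ and on $\varphi,\varphi'\in\mathcal S_0$, but not on $\gamma$.
\end{proposition}

\begin{proof}
Fix $s<\theta$, and split $[0,s]$ into $\kappa$ windows of length $\delta$, with endpoints $\sigma_j=j\delta$. We choose $s$ and $\delta$ such that $\sqrt{\theta-s}+\delta^{1/4}\le\gamma$. We write $n_j=n_{\sigma_j}$, $P_j=P(n_j)$ and $A^j=A_{\ell_{\sigma_j}}$.

\step{Step 1: a corrected observable.} At finite $\beta$, define
\[
f^0=u,\qquad f^j=M_{\sigma_j}\Phi(A^jf^{j-1}),\qquad F=\beta^{1/2}L^{-1}\sum_x\varphi_L(x)f^\kappa(x).
\]
By \ref{P1}, $f^j=m_{\sigma_j}$ in the limit. Hence $\bE_s(f^\kappa-u)=0$, and Proposition \ref{pro:mono}(ii) gives $\lim\|F-Y(\varphi)\|_2=0$.

The gradients of $F$ and $Y(\varphi)$ are nevertheless different. Let $e$ be a unit vector. By the chain rule,
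\[
\beta^{-1/2}L\,X(e\cdot F)=u\times\big(A^1D_1A^2D_2\cdots A^\kappa D_\kappa\,\varphi_Le\big),\qquad D_j=M_{\sigma_j}D\Phi(A^jf^{j-1})^T .
\]
In the limit $D_j=P_j$. The operator $A^j$ fixes $\G_{\sigma_j}$-measurable variables, and it commutes with $\varphi_L$ up to a negligible error. Therefore
\begin{equation}\label{gradient}
\lim\big\|\beta^{-1/2}L\,X(e\cdot F)-\varphi_L\,u\times\mathsf Te\big\|_*=0,\qquad\mathsf T:=P_0P_1\cdots P_\kappa .
\end{equation}

\step{Step 2: the transport $\mathsf T$ is conformal.} By \eqref{cov},
\[
P_{j+1}\,\bE_{\sigma_{j+1}}[P_j]\,P_{j+1}=\frac{M_{\sigma_{j+1}}}{M_{\sigma_j}}P_{j+1}+O(\delta^{3/2}).
\]
Iterating this identity, we get
\begin{equation}\label{conformal}
\bE_s[\mathsf T^T\mathsf T]=M_sP_\kappa+O(\sqrt\delta).
\end{equation}
The projection from $n_{j+1}^\perp$ to $n_j^\perp$ has determinant $n_j\cdot n_{j+1}$, whose conditional mean given $\G_{\sigma_{j+1}}$ is $M_{\sigma_{j+1}}/M_{\sigma_j}$. Hence $\bE_s[(u\times\mathsf Te)\cdot\mathsf T(n_s\times e)]=M_s|P_\kappa e|^2$. Together with \eqref{conformal}, this gives
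\begin{equation}\label{holomorphic}
\bE|u\times\mathsf Te-\mathsf T(n_s\times e)|^2\lesssim\sqrt\delta .
\end{equation}

Let $N(\varphi)$ be the martingale part of $F(u_{L^2t})$. By \eqref{gradient}, the bracket of $N(\varphi)$ and $N(\varphi')$ has density $2\lambda\sum_x\varphi_L\varphi'_L\,\mathsf T^T\mathsf T(x)$, up to $o(1)$ in $L^1$. By \eqref{ergodic} we may replace $\mathsf T^T\mathsf T$ in this sum by its conditional mean. The claim on the bracket now follows from \eqref{conformal} and \eqref{holder}.

\step{Step 3: reduction of the drift to a rigid rotation.} By \eqref{generator} and \eqref{gradient},
\[
L^2\mathcal L(e\cdot F)=-\beta^{-1/2}L\,\D g,\qquad\lim\|g-\varphi_L(\lambda\,u\times\mathsf Te+\mu\,\mathsf Te)\|_*=0 .
\]
By \eqref{holomorphic}, $g$ is within $O(\gamma)$ of $\varphi_L\mathsf Tv$, where $v=\lambda\,n_s\times e+\mu P_\kappa e$. We have
\[
v-\mathsf Tv=\sum_{j<\kappa}c_jn_j,\qquad c_j=n_j\cdot P_{j+1}\cdots P_\kappa v,
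\]
and $c_j$ is bounded and regular at level $\sigma_j$. By Proposition \ref{pro:null}, $g$ is within $O(\gamma)$ of $\varphi_Lv$, modulo fields with zero divergence.

By \eqref{holder}, at the same cost we may replace $v(x)$ with the vector $\hat v=\lambda\,n\times e+\mu P(n)e$, which does not depend on $x$. Let $\fg$ be a corrector of level $s$ with excess $\gamma^2$. The field $(\varphi_Le_a)^\fg-\varphi_Le_a$ is negligible in $\ell^2$. We put
\[
S^a=\beta^{-1/2}L\,\D(\varphi_Le_a)^\fg,\qquad\text{so that}\qquad\beta^{-1/2}L\,\D\Big(\sum_a\hat v^a(\varphi_Le_a)^\fg\Big)=\hat v\cdot S+O(\beta^{-1/2}).
\]
By Lemma \ref{lem:LZ}, the time integrals of $L^2\mathcal L(e\cdot F)$ and of $-\hat v\cdot S$ differ in the limit by $O(\gamma)$ in $L^2$.

\step{Step 4: closing the equation.} Let $\tilde Y=Y(-\Delta\varphi)$ and $\mathcal E=\|\nabla\varphi\|_{L^2}^2$. We have
\[
\lim\E|S|^2\le(2M_s+3\gamma^2)\mathcal E,\qquad\lim\E|\tilde Y|^2\le2M_s\mathcal E,\qquad\lim\E[S\cdot(n\times\tilde Y)]=2M_\theta\mathcal E .
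\]
The first bound is \eqref{score}. The second follows from Proposition \ref{pro:mono}(ii) and \ref{P1}. For the third we use \eqref{ward}. The derivative of $n$ contributes $O(\beta^{-1/2})$, and the derivative of $\tilde Y$ contributes $\mathcal E\sum_ae_a\cdot(n\times(e_a\times m_\theta))=2M_\theta\mathcal E$. Adding up,
\[
\lim\big(\E|S-n\times\tilde Y|^2+\E(n\cdot\tilde Y)^2\big)\le7\gamma^2\mathcal E .
\]
Since $\gamma$ is arbitrary and $\Delta\mathcal S_0=\mathcal S_0$, the first claim of the proposition follows. Moreover $\hat v\cdot S$ is within $O(\gamma)$ of $e\cdot(\lambda+\mu\,n\times)\tilde Y$. It\^o's formula for $F$, combined with Steps 1 and 3, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \ref{GD} and Lemma \ref{lem:LZ}, $u^L_t(\varphi)-A_Lu_0\int\varphi$ tends to zero in $L^2$. If $\theta<1$, then $A_Lu=m_\theta$ has length $1-\theta$, and its direction is uniform by rotation invariance. If $\theta\ge1$, then $\lim\|A_Lu\|_2\le\|m_\sigma\|_2=1-\sigma$ for every $\sigma<1$. This proves (i).

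By \eqref{tight} it suffices to prove (ii) for $\varphi\in\mathcal S_0$. We extract a subsequence along which Proposition \ref{pro:mart} holds with $\gamma\to0$, and along which $(n,Y,N)$ converges in law on a countable dense set of times and test functions. By \eqref{tight} the limit extends to all $(t,\varphi)$, and the time integrals pass to the limit.

The limiting brackets depend only on $n$, which is measurable at time zero. By the martingale central limit theorem, conditionally on $(n,Y_0)$ the process $N$ is a cylindrical Wiener process on $L^2(\R^2;n^\perp)$ with variance $2\lambda(1-\theta)$. Thus $Y$ takes values in $n^\perp$ and solves \eqref{limit} weakly. We identify $n^\perp$ with $\mathbb C$, so that $n\times$ becomes $i$. Duhamel's formula then reads
\[
Y_t(\varphi)=Y_0\big(e^{t(\lambda+i\mu)\Delta}\varphi\big)+\int_0^tdN_r\big(e^{(t-r)(\lambda+i\mu)\Delta}\varphi\big).
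\]
By \eqref{tight}, the first term tends to zero in $L^2$ as $t\to\infty$. Since $(n,Y)$ is stationary, its law is the one stated. The limit does not depend on the subsequence, and (ii) follows.
\end{proof}

\section{Application to the relaxation of a spin}\label{sec:relax}

Let $T_t$ be the semigroup of \eqref{dLLG} on $L^2(\nu_\beta)$. We first show that, at all times, it acts on a spin as a spatial average at the diffusive scale. Note that $m_\sigma=0$ for $\sigma\ge1$, by \ref{P1}.

\begin{proposition}\label{pro:heat}
For every sequence of times $t$, one has $\lim\|T_tu-A_{1+\sqrt t}\,u\|_2=0$.
\end{proposition}

\begin{proof}
Let $L$ have level in $(0,1)$ and let $\varphi\in\mathcal S_0$. We condition on $u_0$ in Proposition \ref{pro:mart} and let $\gamma\to0$. In the limit, $r\mapsto T_{L^2r}Y$ then solves \eqref{limit} without noise. Hence $\lim\|T_{L^2r}Y(\varphi)\|_2\lesssim\|e^{\lambda r\Delta}\varphi\|_{\dot H^{-1}}$ for every fixed $r$. Since $T$ is a contraction semigroup,
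\begin{equation}\label{decay}
\lim\|T_tY(\varphi)\|_2=0\qquad\text{whenever }t/L^2\to\infty .
\end{equation}

Let $a\in[0,\infty]$ be the level of $1+\sqrt t$, and suppose that $0<\eta<\tau<\min(a,1)$. The semigroup commutes with translations. Choosing for $\hat\varphi$ a Littlewood-Paley function, we see that up to $o(1)$ the quantity $\|T_t(m_\eta-m_\tau)\|_2^2$ is bounded by a multiple of the sum of $\beta^{-1}\|T_tY(\varphi)\|_2^2$ over the dyadic $L\in[\ell_\eta,\ell_\tau]$. There are $O(\beta)$ terms, and \eqref{decay} holds uniformly among them, so the sum tends to zero.

By \eqref{holder} we conclude that $T_t(u-m_{\min(a,1)})\to0$. This settles the case $a\ge1$. If $a<1$, then $m_a=A_{1+\sqrt t}\,u$, and $T_tm_a-m_a\to0$ by Lemma \ref{lem:LZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
Let $C(x)=\E[u(0)\cdot u(x)]$, and consider a sequence $x$ such that $1+|x|$ has level $b\in[0,\infty]$. We claim that $\lim C(x)=(1-b)_+^2$. For $b=0$ this follows from \ref{GD}.

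Let $b>0$, and assume by symmetry that $x_1\ge|x_2|$. We apply Lemma \ref{lem:spectral} to the components of $u$. On the support of $\rho$, the number $z=se^{iq}$ satisfies $|1-z^2|\lesssim1-|z|$. A step $\pm(2,\pm2)$ near $x$ therefore changes $C$ by $O(1/|x|)$. By \ref{GD}, a unit step changes it by $O(\beta^{-1/2})$. Hence for every $\tau<b$
\[
\lim C(x)=\lim A_{\ell_\tau}^2C(x)=\bE[m_\tau\cdot m_\tau(x)].
\]
If $b\ge1$ we let $\tau\uparrow1$. If $b<1$ we let $\tau\uparrow b$, and we use that $m_b(x)=m_b$ by \ref{GD}. In both cases the claim follows from \ref{P1}.

Thus $C(x)=(1-\log(1+|x|)/(2\pi\beta))_+^2+o(1)$, uniformly in $x$. By Proposition \ref{pro:heat}, $\E[u_0(0)\cdot u_t(x)]=A_{1+\sqrt t}\,C(x)+o(1)$, uniformly in $t$ and $x$. Under the kernel of $A_{1+\sqrt t}$ centred at $x$, the function $\log(1+|\cdot|)$ differs from $\log(1+|x|+\sqrt t)$ by $O(1)$ in mean. This proves the theorem.
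\end{proof}

\appendix

\section{The Gibbs measure}\label{app}

Diagonal reflections are available on a square with free boundary conditions, while Gaussian domination is available on a torus. We connect the two by adding a magnetic field, following Fr\"ohlich and Rodriguez. We use the Lee-Yang theorem in the form \cite[Proposition 6]{FR}: on a finite graph, the partition function $\mathcal Z$ of the ferromagnetic Heisenberg model with complex fields $h_x$ does not vanish if all $h_x$ belong to $\Omega=\{h\in\mathbb C^3:\mathrm{Re}\,h^1>|h^2|+|h^3|\}$.

\begin{proof}[Proof of Proposition \ref{pro:gibbs}]
\textbf{Step 1: boundary conditions.} Let $v\in\R^3$ with $v^1\ge|v^2|+|v^3|$, and add $zv$ to the field at one site $x$. As a function of $z$, the partition function is the Laplace transform of a complex measure on $[-|v|,|v|]$, and it has no zero in $\{\mathrm{Re}\,z\ge0\}$. Its Hadamard factorization gives $\mathrm{Re}\,\partial_z\log\mathcal Z\ge-|v|$ at $z=0$. The complex expectation of $v\cdot u(x)$ therefore stays in a fixed half-plane.

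Consider fields which equal $he_1$ outside a fixed finite set. As functions of $h$ and of the remaining fields, the expectations of $u(x)$ on all finite graphs form a normal family. Compare growing tori with growing squares with free boundary. For large real fields the difference of the two expectations tends to zero, by Dobrushin's uniqueness criterion. By Vitali's theorem it does so for all fields in $\Omega$.

These functions are the logarithmic derivatives of the Laplace transforms of the local marginals. Hence, in a constant field $he_1$ with $h>0$, the periodic and the free measures have a common limit. This limit is invariant under the symmetries of $\Z^2$. It satisfies \ref{RP}, because on a centred square the two sides of a mirror are independent and symmetric given the spins on the mirror.

\step{Step 2: Gaussian domination.} On an even torus, attach Euclidean isometries $R,R'$ of $\R^3$ to the two ends of each edge, and give the edge the weight $\exp(-\frac\beta2|Ru(x)-R'u(y)|^2)$. Call the edge trivial if $R=R'$. We follow \cite{FSS}, see also \cite{Biskup}. Among the choices which maximize the partition function, take one with the fewest non-trivial edges. Suppose that it has such an edge, and apply the Cauchy-Schwarz inequality for the reflection which bisects it. Both reflected choices are again maximizers, and all their bisected edges are trivial. One of them has fewer non-trivial edges, which is a contradiction. Hence the trivial choice is a maximizer.

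Taking $R'=\mathrm{id}$, and for $R$ the translation by $B_i(x)$, gives the first bound in \ref{GD}. Taking for $R$ the rotation with vector $B_i(x)$ gives the second, because $Ru\cdot u'\ge u\cdot u'+B_i\cdot J_i-\frac12|B_i|^2$.

Finally we take a limit point as $h\downarrow0$ and average it over $O(3)$. Both operations preserve \ref{RP}, \ref{GD} and the lattice symmetries, and the result is a Gibbs measure in zero field.
\end{proof}

\end{document}
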